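\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\e}{\mathbb{E}}
\newcommand{\he}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Local algorithms match shallow quantum circuits\\ in diluted spin glass models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every diluted spin glass model, at every density, classical local algorithms come arbitrarily close to any energy reached by a local quantum circuit, such as the QAOA, of depth up to a small multiple of $\log N$. They also match every algorithm of bounded sensitivity, whatever its running time. Both results come from one theorem: on a unimodular tree, a process whose distant branches are asymptotically independent is a limit of factors of i.i.d.
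\end{abstract}

\section{Introduction.}

Fix an integer $p\geq 2$, a finite set $\Sigma$ of spin values and a random function $\theta:\Sigma^p\to\mathbb{R}$ with $\e\|\theta\|_\infty<\infty$. An instance $G$ on $N$ vertices is a collection of clauses. Each clause $c$ consists of a $p$-tuple of vertices and a function $\theta_c$ of their spins $\sigma_c$. In the diluted model of density $\alpha$, the number of clauses is Poisson with mean $\alpha N$, their vertices are independent and uniform, and the $\theta_c$ are independent copies of $\theta$. We seek $\sigma\in\Sigma^N$ with a large value of the energy
$$
\En_G(\sigma)=\frac1N\sum_{c}\theta_c(\sigma_c).
$$

{\bf Example 1.} ($p$-spin and $K$-sat) Take $\Sigma=\{-1,+1\}$ and, with independent random signs $J,J_1,\ldots,J_p$,
$$
\theta=J\sigma_1\cdots\sigma_p
\qquad\mbox{or}\qquad
\theta=-\prod_{l\leq p}\frac{1+J_l\sigma_l}{2}.
$$

{\bf Example 2.} (Cuts and colorings) Take $p=2$ and $\theta={\bf 1}\{\sigma_1\neq\sigma_2\}$.

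\medskip
For $K$-sat and the even $p$-spin model, the largest energy is now understood. The bounds on the free energy of Franz and Leone \cite{FL} and of Panchenko and Talagrand \cite{PT} were recently shown to be exact \cite{OAI,P}. Here we ask which energies can be found by an algorithm.

Give every vertex and clause an independent uniform seed. A \emph{local algorithm} of radius $k$ computes each spin $\sigma_i$ by applying one measurable rule to the ball of radius $k$ around $i$, with its functions $\theta_c$ and its seeds. Neither $k$ nor the rule depends on $N$. Let
$$
\ALG(\alpha)=\sup\,\lim_{N\to\infty}\e\,\En_G(\sigma),
$$
with the supremum over all local algorithms. This value can be strictly below the largest energy \cite{GS,CGPR}, so one would like to know whether more powerful algorithms can pass it.

A much studied candidate is the quantum approximate optimization algorithm (QAOA) of \cite{QAOA}. At depths one and two it was matched by local algorithms on particular problems \cite{H,M}. At larger depth it was found to beat the unconditional classical guarantees then available \cite{BFMVZ}. Upper bounds valid at every depth have come from the overlap gap property \cite{FGG,CLSS,JMSS} and are asymptotic in the degree. They do not compare quantum and classical algorithms at a given $\alpha$.

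We make this comparison for every model and every $\alpha$. Theorem \ref{quantum} shows that no local quantum circuit of depth at most $c_0\log N$ exceeds $\ALG(\alpha)$. It also covers deterministic instances of large girth. Theorem \ref{sens} gives the same bound for every algorithm whose output distribution moves by a bounded amount when one clause is added. The proofs do not compute $\ALG(\alpha)$. They convert the given algorithm into a local one, by means of Theorem \ref{main}.

\section{A general simulation principle.}

A \emph{tree} is a connected, locally finite instance whose vertex--clause incidence graph has no cycle. It may carry additional marks. The distance $d(u,v)$ is the number of clauses on the path from $u$ to $v$. A random rooted tree $(T,o)$ is \emph{unimodular} if it satisfies the mass transport principle
$$
\e\sum_v f(T,o,v)=\e\sum_v f(T,v,o)\qquad\mbox{for all measurable } f\geq 0 .
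$$
Local limits of finite instances are unimodular \cite{AL}. The local limit of the diluted model is the Galton--Watson tree $T_\alpha$, in which each vertex starts a Poisson$(\alpha p)$ number of new clauses. We always include independent uniform labels on the vertices among the marks, so that $T$ has no symmetries.

A \emph{process} $\mu$ assigns to $T$ a law $\mu_T$ of spins on its vertices, measurably and without reference to the root. Equivalently, it is a unimodular random triple $(T,o,\sigma)$. Its energy is
$$
e(\mu)=\frac1p\,\e\sum_{c\ni o}\theta_c(\sigma_c).
$$
A process is a \emph{factor of i.i.d.} if each $\sigma_v$ is the same measurable function of the tree rooted at $v$ and of independent seeds. By martingale convergence, a factor is approximated in probability by local algorithms. Thus $\ALG(\alpha)$ is the supremum of $e(\mu)$ over factors on $T_\alpha$.

A pair $(c,v)$ with $v\in c$ is a \emph{half-edge}. Its \emph{branch} $B=B(c,v)$ is the set of vertices that remain connected to $v$ when $c$ is removed. The depth of $w\in B$ is $d(v,w)$, and $B_{\geq r}$, $B_{\leq r}$ are the corresponding parts of $B$. For sets of vertices, $I(A;A'\,|\,A'')$ denotes the conditional mutual information of their spins under $\mu_T$, with $T$ fixed. We write $D$ for relative entropy and $\|\cdot\|$ for total variation distance.

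Let $I_r(c)$ be the relative entropy of the joint law of the $p$ configurations on $B_{\geq r}(c,v)$, $v\in c$, with respect to the product of its $p$ marginals. It is nonincreasing in $r$. Our only assumption on the process is that
\begin{equation}
\lim_{r\to\infty}I_r(c)=0\quad\mbox{for every clause $c$, almost surely.}
\label{D}
\end{equation}

\begin{theorem}\label{main}
Let $\mu$ be a process on a unimodular tree that satisfies (\ref{D}). For every $k\geq1$ and $\eta>0$ there is a factor of i.i.d. $\nu$ such that the restrictions of $\mu_T$ and $\nu_T$ to the ball of radius $k$ around $o$ are at expected total variation distance at most $\eta$.
\end{theorem}

Condition (\ref{D}) holds if $\mu_T$ is finitely dependent, that is, if sets farther apart than some fixed distance have independent spins. It also holds for an extremal Gibbs state, since the Markov property gives $I_r(c)\leq\sum_{v\in c}I(v;B_{\geq r}(c,v))$. In that case it follows from non-reconstruction. See \cite{L} for the general question of which processes on trees are factors.

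The output of a local algorithm is finitely dependent. So the processes satisfying (\ref{D}) have the same closure as the factors and, by dominated convergence,
\begin{equation}
\ALG(\alpha)=\sup\bigl\{e(\mu):\ \mu\mbox{ is a process on $T_\alpha$ satisfying (\ref{D})}\bigr\}.
\label{ALG}
\end{equation}

The proof inserts the clauses in random order and resamples the spins near each new clause. The difficulty is that a local resampling is only approximately correct. A larger radius reduces the error, but also increases the factor by which later steps can amplify it. We avoid this in two steps. Section 3 replaces $\mu$ by a Markov law for which resampling is exactly local. Section 4 deals with the remaining error by letting a clause fail. Each of its vertices then invents the spins it needed from the others, so every vertex continues to see the exact law.

Markov approximations on trees are used in Bowen's entropy theory \cite{B}. Local resampling with an acceptance test is familiar from perfect sampling, see e.g. \cite{FGY}. The count of decreasing chains in Proposition \ref{stab} is the standard one, as in \cite{NO}.

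\section{The Markov approximation.}

Fix $k$ and $\eps\in(0,1)$. Call a clause \emph{good} if its vertices have degree at most $\Delta$ and $I_r(c)\leq\eps^2$. By (\ref{D}) we can choose $\Delta,r\geq1$ so that, with probability at least $1-\eps$, all clauses in the ball of radius $k$ around $o$ are good.

Give the clauses independent uniform variables $\xi_c\in[0,1]$, and let $F_t$ be the forest of good clauses with $\xi_c>t$. In this section and the next, branches and distances refer to $F_t$ unless stated otherwise. The spins still have the law $\mu=\mu_T$. For a function of the half-edges of $F_t$ we put
$$
\he f=\e\sum_{c\ni o,\ c\in F_t} f(c,o).
$$

Let $B=B(c,v)$ and let $\bar B$ be the union of the other branches at $c$. Revealing a spin increases mutual information by at most $\log|\Sigma|$. Since $c$ is good,
\begin{equation}
I(B;\bar B)\leq L:=1+p(p\Delta)^r\log|\Sigma| .
\label{L}
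\end{equation}
Mutual information is continuous along increasing $\sigma$-algebras. Therefore
\begin{equation}
\kappa_m(c,v):=I(B;\bar B\,|\,B_{\leq m})=I(B;\bar B)-I(B_{\leq m};\bar B)
\label{kappa}
\end{equation}
decreases to zero as $m\to\infty$, and $\he\kappa_m\to0$ for each $t$.

Take $R\geq\max(r,k)$ and define the \emph{windows}
$$
W_c=\bigcup_{v\in c}B_{\leq R}(c,v),\qquad W_v=\{u:\ d(u,v)\leq R+1\}.
$$
Note that $W_c\subseteq W_v$ for $v\in c$. Once a clause $c$ is chosen as the origin, we write $c(w)$ for the clause through which the vertex $w$ is reached, with $c(v)=c$ for $v\in c$. We put
$$
S_w=W_w\setminus W_{c(w)} .
$$
This is the layer at depth $R+1$ of the branch $B(c(w),w)$. For $w\in B=B(c,v)$, let
$$
\ell(c,v;w)=I\bigl(S_w\,;\,W_{c(w)}\setminus B\ \big|\ W_{c(w)}\cap B\bigr).
$$
This measures what is lost when $S_w$ is predicted from the window $W_{c(w)}$ without looking across $c$. The sum of these losses over $w$ need not be small. It becomes small when we discount by distance.

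\begin{proposition}\label{damp}
There are $t\in(0,\eps)$ and a sequence $R\to\infty$ along which
$$
\Lambda_R:=\he\sum_{w\in B(c,v)}(1-\eps)^{d(v,w)}\,\ell(c,v;w)\to0 .
$$
\end{proposition}

{\bf Proof.}
We first bound the undiscounted sum
$$
U_R(t)=\he\sum_{w\in B(c,v),\ w\neq v}\ell(c,v;w).
$$
By mass transport, we may fix the half-edge $(c',w)$, where $c'=c(w)$, and sum over the clauses $c\neq c'$ that lie in the other branches at $c'$. The vertex $v$ is then the vertex of $c$ nearest to $w$. Let
$$
A=B_{\leq R+1}(c',w),\qquad O=W_{c'}\setminus B(c',w),\qquad J=I(A;O),
$$
and set $J=0$ if $c'\notin F_t$. Given $T$, the quantity $J$ depends on the presence in $F_t$ of finitely many clauses. It increases when a clause is added, because $A$ and $O$ grow. By (\ref{L}), $0\leq J\leq L$.

Deleting $c$ leaves $A$ unchanged and removes from $O$ the set $O_c=W_{c'}\setminus B(c,v)$. Denote the resulting value of $J$ by $J^{-c}$. The chain rule gives
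$$
\ell(c,v;w)=I\bigl(S_w;O_c\,\big|\,(A\setminus S_w)\cup(O\setminus O_c)\bigr)
\leq I(A;O_c\,|\,O\setminus O_c)=J-J^{-c}.
$$
By Russo's formula,
$$
\e_\xi\sum_{c\in F_t}(J-J^{-c})\leq-\frac{d}{dt}\,\e_\xi J .
$$
Hence $\int_0^1U_R(t)\,dt\leq\Delta L$ for every $R$. By Fatou's lemma, there are $t\in(0,\eps)$, a constant $K$ and a sequence $R\to\infty$ along which $U_R(t)\leq K$.

Now let $d(v,w)=n\leq R$. Then $B_{\leq R-n}\subseteq W_{c(w)}\cap B$ and $S_w\subseteq B$, so
$$
\ell(c,v;w)\leq I(B;\bar B\,|\,W_{c(w)}\cap B)\leq\kappa_{R-n}(c,v).
$$
For each fixed $m$ and large $R$ in our sequence we get
$$
\Lambda_R\leq\sum_{n\leq m}(p\Delta)^n\,\he\kappa_{R-n}+(1-\eps)^mK .
$$
Let $R\to\infty$ and then $m\to\infty$.
\qed

From now on we fix this $t$ and take $R$ from this sequence.

A \emph{cluster} is a single vertex or the vertex set of a connected family of clauses of $F_t$. For a finite cluster $C$, let $W(C)=\bigcup_{v\in C}W_v$ and define
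\begin{equation}
\pi_C(y)=\frac{\prod_{v\in C}\mu(y_{W_v})}{\prod_{c\subseteq C}\mu(y_{W_c})^{p-1}},
\qquad y\in\Sigma^{W(C)},
\label{pi}
\end{equation}
with $0/0=0$. If a clause $c\subseteq C$ is chosen as the origin, this reads
\begin{equation}
\pi_C(y)=\mu(y_{W_c})\prod_{w\in C}\mu\bigl(y_{S_w}\,\big|\,y_{W_{c(w)}}\bigr).
\label{seq}
\end{equation}
The sets $W_c$ and $S_w$, $w\in C$, partition $W(C)$, because no vertex outside $B(c(w),w)$ is within distance $R+1$ of $S_w$. So $\pi_C$ is a probability measure, sampled by taking the vertices $w$ in order of depth. The sampling can equally start from any vertex of $C$. It follows that $\pi_C$ restricts to $\pi_{C'}$ for every cluster $C'\subseteq C$. In particular, it agrees with $\mu$ on each $W_v$, $v\in C$.

Removing the origin $c$ splits $C$ into the clusters $C_v=C\cap B(c,v)$, $v\in c$. Let
$$
K_v=W(C_v)\cap B_{\geq r}(c,v)=W(C)\cap B_{\geq r}(c,v).
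$$
Write $|w|$ for the depth of $w$ in its branch at $c$. The set $W(C)$ is the disjoint union of the sets $K_v$ and the \emph{center} $\{w:|w|<r\}$.

Let $\Pi$ be the law of $(y_{K_v})_{v\in c}$ under $\pi_C$. Its marginal $\Pi_v$ is also the law of $y_{K_v}$ under $\pi_{C_v}$. Put
$$
\Pi^0=\bigotimes_{v\in c}\Pi_v,\qquad \delta(c,C)=\|\Pi-\Pi^0\| .
$$

\begin{proposition}\label{indep}
We have $\delta(c,C)\leq(p+1)(\eps+\sqrt{a_1}+\sqrt{a_2})$, where
$$
a_1=\sum_{u\in C,\ |u|<r}\kappa_R(c(u),u),\qquad
a_2=\sum_{u\in C,\ |u|=r}\ \sum_{w\in C\cap B(c(u),u)}\ell(c(u),u;w).
$$
\end{proposition}

{\bf Proof.}
We modify (\ref{seq}) twice. Each $w\in C$ with $|w|\geq r$ lies in the branch $B(c(u),u)$ of a unique $u$ with $|u|=r$. In the factor of $w$, condition only on the spins in $W_{c(w)}\cap B(c(u),u)$. Conditional laws given null events may be chosen arbitrarily. Call the new law $\pi'$. Since $\pi_C$ agrees with $\mu$ on each $W_w$, the chain rule gives $D(\pi_C\|\pi')=a_2$.

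Next let $C_0=\{u\in C:|u|<r\}$. The remaining factors in (\ref{seq}) form $\pi_{C_0}$. Replace them by the restriction of $\mu$ to $W(C_0)$, and call the result $\pi''$. Let $P_u$ be the set of vertices sampled before $S_u$. It contains $W_{c(u)}$, and its intersection with $B(c(u),u)$ is $B_{\leq R}(c(u),u)$. Thus, by the chain rule and (\ref{kappa}),
$$
D(\pi''\|\pi')=\sum_{u\in C_0}I\bigl(S_u;P_u\,\big|\,W_{c(u)}\bigr)\leq a_1 .
$$

Under $\pi''$, the spins in $W(C_0)$ have law $\mu$. Since $c$ is good, Pinsker's inequality shows that their restrictions to the sets $B_{\geq r}(c,v)$, $v\in c$, have a joint law within $\eps$ of a product. Every later step reads and writes spins in only one of these sets. So the law of $(y_{K_v})_{v\in c}$ under $\pi''$ is also within $\eps$ of a product.

By Pinsker's inequality again, $\Pi$ is within $\gamma=\eps+\sqrt{a_1}+\sqrt{a_2}$ of a product measure. Each factor of that product is within $\gamma$ of the corresponding $\Pi_v$, and the claim follows.
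\qed

We will also need the fact that $\Pi$ and $\Pi^0$ differ only near $c$. Let
\begin{equation}
C^*=\{w\in C:\ |w|\leq R+r\}.
\label{star}
\end{equation}
If $w\in C_v\setminus C^*$ then $W_w\subseteq K_v$. So the factor of $w$ in (\ref{seq}) involves only $y_{K_v}$. Each of $\pi_C$, $\Pi$ and $\Pi^0$ is the corresponding measure for $C^*$ multiplied by these same factors. In particular, $\delta(c,C)=\delta(c,C^*)$.

\section{The gluing scheme.}

Give the clauses of $F_t$ independent uniform times $s_c\in[0,1]$. We will open the clauses with $s_c\leq1-\eps$ in order of time. At first, only the clauses in a finite set $\mathcal F$ are allowed to open. We condition on $T$, $(\xi_c)$ and $(s_c)$.

At each moment the open clauses divide the vertices into clusters. Every open clause will be either accepted or rejected, and the components formed by accepted clauses are called \emph{teams}. Each vertex $x$ holds a private configuration $y^x\in\Sigma^{W(C)}$, where $C$ is its current cluster. Initially $C=\{x\}$, and $x$ uses its seed to draw $y^x$ from $\mu$ on $W_x$.

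Suppose that $c$ opens and merges the clusters $C_v$, $v\in c$, into $C$. The vertices of $c$ pool the configurations $z_v=y^v_{K_v}$ to form $z=(z_v)_{v\in c}$. The clause is accepted with probability
$$
\min\bigl(1,\Pi(z)/\Pi^0(z)\bigr).
$$
The private configurations are then updated as follows, with all randomness taken from the seed of $c$.

\begin{itemize}
\item[(a)] If $c$ is accepted, fill in the center by sampling from $\pi_C(\,\cdot\,|\,z)$. Every $v\in c$ adopts the resulting configuration.

\item[(b)] If $c$ is rejected, each $v\in c$ draws its own tuple $z'$ with probability proportional to $(\Pi(z')-\Pi^0(z'))_+$, subject to $z'_v=z_v$. It then adopts a sample from $\pi_C(\,\cdot\,|\,z')$.

\item[(c)] A vertex $x\in C_v$ in the team of $v$ copies the new configuration of $v$. Every other $x\in C_v$ keeps $y^x_{K_v}$ and draws the rest from $\pi_C(\,\cdot\,|\,y^x_{K_v})$. All these vertices use the same random numbers.
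\end{itemize}

\begin{proposition}\label{exact}
At all times, $y^x$ has law $\pi_C$, where $C$ is the cluster of $x$, and the members of a team hold the same configuration. A clause $c$ whose opening creates the cluster $C$ is rejected with probability $\delta(c,C)$.
\end{proposition}

{\bf Proof.}
We use induction over the openings. The rules preserve agreement within teams. The state of a cluster depends only on the seeds of its own vertices and open clauses, so different clusters are independent. Hence $z$ has law $\Pi^0$, and the probability of rejection is $\sum_z(\Pi^0(z)-\Pi(z))_+=\delta(c,C)$.

Fix $v\in c$ and condition on the whole state of $C_v$, including its teams. The other coordinates of $z$ keep their product law. Since $\Pi$ and $\Pi^0$ have the same marginal $\Pi_v$, the conditional probability of rejection is
$$
\frac{1}{\Pi_v(z_v)}\sum_{z':\,z'_v=z_v}\bigl(\Pi^0(z')-\Pi(z')\bigr)_+
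=\frac{1}{\Pi_v(z_v)}\sum_{z':\,z'_v=z_v}\bigl(\Pi(z')-\Pi^0(z')\bigr)_+ .
$$
So rule (b) is well defined. The vertex $v$ ends up using a given tuple $z'$ with $z'_v=z_v$ with probability
$$
\frac{\min(\Pi(z'),\Pi^0(z'))+(\Pi(z')-\Pi^0(z'))_+}{\Pi_v(z_v)}=\frac{\Pi(z')}{\Pi_v(z_v)} .
$$
Its new configuration therefore has conditional law $\pi_C(\,\cdot\,|\,y^v_{K_v})$.

By rule (c), the new configuration of any $x\in C_v$ has conditional law $\pi_C(\,\cdot\,|\,y^x_{K_v})$, whether or not $x$ is in the team of $v$. The old $y^x_{K_v}$ has law $\Pi_v$, so the new $y^x$ has law $\pi_C$.
\qed

To pass to the infinite tree we specify how the sampling is done. By the remark after (\ref{star}), the acceptance probability depends only on $C^*$ and on spins in $W(C^*)$. Each draw in (a), (b) and (c) can be made in two stages. First make the corresponding draw for $C^*$. Then, in each branch whose spins are being replaced, continue outward with the factors of (\ref{seq}). For each vertex $w$ use a separate uniform variable, extracted from the seed of $c$ in a way that does not depend on $\mathcal F$. The labels on the vertices provide any orderings needed.

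\begin{proposition}\label{stab}
Almost surely, for every finite set $A$ of vertices, the final values $y^x_u$ with $x,u\in A$, and the decisions on clauses that join vertices of $A$, are the same for all sufficiently large $\mathcal F$.
\end{proposition}

{\bf Proof.}
Different components of $F_t$ do not interact, so we may assume that $A$ is connected. Call the listed quantities the data on $A$. A value $y^x_u$ may be undefined. Let $Q_c$ be the set of vertices of depth at most $2R+r+1$ in the branches at $c$. It contains $W(C^*)$.

If $Q_c$ does not meet $A$, then $A$ lies deep inside one branch at $c$, and opening $c$ does not change the data on $A$.

If $Q_c$ meets $A$, then $A'=A\cup Q_c$ is connected. The new data on $A$ are determined by the old data on $A'$, the set of open clauses meeting $A'$, and the seed of $c$. Indeed, the first stage of each draw reads only spins in $Q_c$. The second stage computes the spin at $u$ by following the path from $c$ toward $u$. Whether $x$ is in the team of a vertex of $c$ is decided along the path from $x$ to $c$. Both paths lie in $A'$.

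Now explore backward in time from $A$, adding $Q_c$ whenever we pass the opening of a clause $c$ for which $Q_c$ meets the current set. Each clause found is the end of a chain of clauses that starts near $A$, has decreasing times and takes steps of bounded length. Degrees in $F_t$ are bounded, so the expected number of such chains of length $n$ is at most $|A|K^n/n!$ for a constant $K$. The exploration is therefore finite almost surely. Once $\mathcal F$ contains all clauses meeting the explored set, the final data on $A$ do not depend on $\mathcal F$.
\qed

{\bf Proof of Theorem \ref{main}.}
Let $\mathcal F$ increase to the set of all clauses, and let $\tau_x$ be the limiting final value of $y^x_x$. By Proposition \ref{stab} this does not depend on how $\mathcal F$ increases. So $\tau$ is a factor of i.i.d., with $\xi_c$ and $s_c$ included among the seeds.

Proposition \ref{exact} passes to the limit. The restriction of $y^o$ to $W_o$ has law $\mu$, and we extend it to a sample $\sigma$ from $\mu_T$. Suppose that every clause in the ball of radius $k$ in $T$ belongs to $F_t$, is opened and is accepted. Then the ball lies in $W_o$ and in the team of $o$, so $\tau=\sigma$ on it. It remains to show that this event is likely.

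A good clause is missing from $F_t$ or is never opened with probability at most $2\eps$. If it is opened, its probability of rejection is bounded by Proposition \ref{indep}, applied to $C^*$. A vertex $w$ contributes to $a_2$ only if all $d(u,w)$ clauses between $u$ and $w$ have times at most $1-\eps$. This has probability $(1-\eps)^{d(u,w)}$, and the times are independent of the quantities $\ell$. Each half-edge $(c(u),u)$ with $|u|\leq r$ arises from a bounded number of origins $c$. Mass transport therefore gives
$$
\he(a_1+a_2)\leq K\bigl(\he\kappa_R+\Lambda_R\bigr),
$$
where $K$ depends only on $p,\Delta,r$, and $a_1=a_2=0$ for unopened clauses. By Proposition \ref{damp}, the right side tends to zero. So $a_1+a_2\to0$ in probability at the clauses containing $o$ and, by unimodularity, at all clauses in the ball.

Let $n_k$ be the number of clauses in the ball of radius $k$ in $T$. We have shown that
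$$
\limsup_{R}\ \mathbb{P}(\tau\neq\sigma\mbox{ on the ball})\leq\eps+\e\min\bigl(1,(p+3)\eps\, n_k\bigr).
$$
Since $n_k$ is finite and does not depend on $\eps$, the right side is below $\eta$ for small $\eps$.
\qed

\section{The bound for quantum circuits.}

In a \emph{local quantum circuit}, each vertex holds a private register and one register for each of its clauses, listed in random order. The registers have arbitrary finite dimensions. Each vertex prepares its registers in a state that may depend on its degree.

A layer has two steps. First each clause applies a quantum channel, which may depend on $\theta_c$, to its $p$ registers. Then each vertex applies a channel, which may depend on its degree, to all of its registers. The channels may change from layer to layer. After $r$ layers, each vertex measures its registers to obtain its spin. We call $r$ the depth.

The QAOA with $r$ rounds is such a circuit, for any choice of angles. Each vertex copies its spin to its clause registers in the computational basis, and each clause applies the phase $e^{-i\gamma\theta_c}$. Each vertex then undoes the copies and applies the mixing rotation.

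\begin{theorem}\label{quantum}
(a) There is $c_0=c_0(\alpha,p)>0$ such that, in the diluted model, every sequence of local quantum circuits of depth at most $c_0\log N$ satisfies
$$
\limsup_{N\to\infty}\e\,\En_G(\sigma)\leq\ALG(\alpha).
$$
(b) Fix a local quantum circuit, a degree bound, a finite set of allowed functions $\theta_c$, and $\eta>0$. There are $g$ and finitely many local algorithms with the following property. On every such instance of girth at least $g$, one of these algorithms has expected energy at least that of the circuit minus $\eta$.
\end{theorem}

In (a), the channels and the dimensions may depend on $N$. Circuits can imitate local algorithms to any accuracy, so the bound is sharp. Part (b) applies, for example, to the QAOA of any fixed depth for the maximum cut of regular graphs of large girth, in every degree.

\medskip
{\bf Proof.}
Channels preserve the trace. So the law of the spins in a finite set is determined by the operations in its backward light cone, and sets with disjoint light cones have independent spins. A circuit of depth $r$ therefore defines a process $\mu$ on any unimodular tree. The light cone of $B_{\geq r+1}(c,v)$ stays inside $B(c,v)$, so $I_{r+1}(c)=0$ and (\ref{D}) holds.

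(a) Let $\mu_N$ be the process on $T_\alpha$ defined by the $N$th circuit. By (\ref{ALG}), $e(\mu_N)\leq\ALG(\alpha)$ for every $N$. If $c_0$ is small, the ball of radius $c_0\log N+2$ around a vertex of $G$ has at most $N^{1/4}$ vertices with probability $1-o(1)$. The usual exploration couples it with the ball in $T_\alpha$ so that they agree with probability $1-o(1)$. This ball determines the law of the spins in the clauses at its center. The sum of $\|\theta_c\|_\infty$ over these clauses is uniformly integrable. Hence $\e\,\En_G(\sigma)=e(\mu_N)+o(1)$.

(b) The laws of rooted instances with the given degree bound and functions form a compact space in the local weak topology. The expected energies of the circuit and of each local algorithm are continuous on it. By Theorem \ref{main}, each unimodular law of trees has an open neighborhood on which some local algorithm loses less than $\eta$ against the circuit. These laws form a closed set, so finitely many of the neighborhoods cover them. Every limit point of uniformly rooted instances with diverging girth is such a law. Thus the cover contains all instances of sufficiently large girth.
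\qed

\section{The bound for algorithms of bounded sensitivity.}

We now drop all assumptions on how the output is computed. An algorithm assigns to each instance, viewed as an unordered collection of clauses, the law of a random vector $x=(x_i)_{i\leq N}$. Each $x_i$ is a probability vector on $\Sigma$, possibly a point mass. Given $x$, the spins $\sigma_i$ are drawn independently from the $x_i$.

Let $G^+$ be obtained from the diluted instance $G$ by adding an independent random clause $c$. The algorithm has \emph{bounded sensitivity} if, given $(G,c)$, its outputs $x$ on $G$ and $x^+$ on $G^+$ can be coupled so that
\begin{equation}
\sum_{i\leq N}|x_i-x_i^+|^2\quad\mbox{is bounded in probability as } N\to\infty.
\label{tight}
\end{equation}
This is a variant of the average sensitivity of \cite{VY}. The changes may occur anywhere in the instance, and the couplings for different pairs of instances need not be consistent.

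\begin{theorem}\label{sens}
Every algorithm of bounded sensitivity satisfies
$$
\limsup_{N\to\infty}\e\,\En_G(\sigma)\leq\ALG(\alpha).
$$
\end{theorem}

Local algorithms satisfy (\ref{tight}). So $\ALG(\alpha)$ is exactly the supremum of the energies compatible with bounded sensitivity. The theorem also covers circuits of fixed depth whose private registers start in any entangled state independent of $G$. For these, adding a clause does not change the law of the spins outside a ball of fixed radius.

\medskip
{\bf Proof.}
Mixing each $x_i$ with the uniform vector in proportion $\eta$ preserves (\ref{tight}) and changes the expected energy by $O(\eta)$. We may therefore assume that all entries of the $x_i$ are bounded below by a positive constant. Let $\sigma$ and $\sigma^+$ be the spins drawn from $x$ and $x^+$.

Fix $s\in(0,1)$. Form $G_s$ by keeping each clause of $G$ with probability $s$, independently of everything else. Let $\lambda_N$ be the empirical distribution of $(G_s,\sigma)$ seen from a uniform vertex. Pass to a subsequence along which $\e\,\En_G(\sigma)$ tends to its upper limit $\En_*$ and $\lambda_N$ converges in distribution. The limit $\lambda$ is almost surely a process on $T_{s\alpha}$, and $\e\, e(\lambda)=s\En_*$.

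We will show that $\lambda$ satisfies (\ref{D}) almost surely. Then (\ref{ALG}) gives
$$
s\En_*\leq\ALG(s\alpha)\leq\ALG(\alpha)+(1-s)\alpha\,\e\|\theta\|_\infty ,
$$
where the last inequality holds because a local algorithm can ignore clauses at random. Letting $s\to1$ will finish the proof.

By (\ref{tight}) and the Cauchy--Schwarz inequality, $\sigma$ and $\sigma^+$ can be coupled to differ at $o(N)$ vertices. So replacing $\sigma$ by $\sigma^+$, or adding $c$, does not affect the limit $\lambda$.

Let $\lambda^1$ be the law of the process $\lambda$ seen from a typical clause. Let $\lambda^0$ be the law obtained by joining the roots of $p$ independent samples from $\lambda$ with an independent clause. Since degrees are Poisson, the tree without its spins has the same law under $\lambda^0$ and $\lambda^1$. The following convergences hold jointly with that of the empirical distribution.
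\begin{itemize}
\item[(i)] Seen from $c$, the pair $(G_s+c,\sigma^+)$ converges to a sample from $\lambda^1$. This is because $c$ is exchangeable with the clauses of $G_s$.
\item[(ii)] Seen from $c$, the pair $(G_s+c,\sigma)$ converges to a sample from $\lambda^0$. This is because $c$ is independent of $(G_s,\sigma)$. The same holds for $(G_s+c',\sigma^+)$ seen from a fresh independent clause $c'$.
\end{itemize}

We first bound $D(\lambda^1\|\lambda^0)$. Condition on the numbers $m$ and $m'$ of kept and discarded clauses. List the clauses of $G^+$ as $c_1,c_2,\ldots$, starting with the kept ones, then $c_{m+1}=c$, and then the discarded ones. Let $i_j$ be the mutual information between $c_j$ and $(\sigma^+,c_1,\ldots,c_{j-1})$. By exchangeability, $i_j$ is nondecreasing in $j$. The clauses are independent, so the chain rule gives $\sum_j i_j\leq N\log|\Sigma|$. Thus
$$
i_{m+1}\leq\frac{N\log|\Sigma|}{m'+1}.
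$$
The left side is the relative entropy of the law of $(G_s,c,\sigma^+)$ with respect to that of $(G_s,c',\sigma^+)$. Relative entropy decreases under maps and is lower semicontinuous under weak convergence. Averaging over $m,m'$ and using (i) and (ii), we obtain
\begin{equation}
\e\, D(\lambda^1\|\lambda^0)\leq\frac{\log|\Sigma|}{(1-s)\alpha}.
\label{finite}
\end{equation}

Next we compare the spins far from $c$. Let $b_n$ be the sum of $|x_i-x_i^+|^2$ over the vertices at distance $n$ in $G_s$ from the vertex set of $c$. By (\ref{tight}), along a further subsequence $(b_n)_{n\geq0}$ converges in distribution to an almost surely summable sequence $(\beta_n)$.

Fix $r<R$. Given the instances and $(x,x^+)$, couple $\sigma$ and $\sigma^+$ optimally on the whole block of vertices at distances from $r$ to $R$, and coordinate by coordinate elsewhere. They still differ at only $o(N)$ vertices. The entries of the $x_i$ are bounded below. So, by Pinsker's inequality, the two blocks differ with probability at most $K(b_r+\cdots+b_R)^{1/2}$ for a constant $K$.

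Let $\mathcal G_r$ be the $\sigma$-algebra generated by the tree and the spins at depth at least $r$. Pass to the limit in this coupling using (i) and (ii), and then let $R\to\infty$. This gives
\begin{equation}
\e\,\|\lambda^1-\lambda^0\|_{\mathcal G_r}\leq\e\min\Bigl(1,K\Bigl(\sum_{n\geq r}\beta_n\Bigr)^{1/2}\Bigr)\to0
\qquad\mbox{as } r\to\infty.
\label{far}
\end{equation}
The distances on the left are nonincreasing in $r$, so they tend to zero almost surely.

Fix a typical $\lambda$. By (\ref{finite}), the density $f=d\lambda^1/d\lambda^0$ exists and $\phi(f)$ is integrable, where $\phi(u)=u\log u-u+1\geq0$. By (\ref{far}), $f_r=\lambda^0(f\,|\,\mathcal G_r)$ tends to $1$ in $L^1$. Jensen's inequality gives $\phi(f_r)\leq\lambda^0(\phi(f)\,|\,\mathcal G_r)$, so the variables $\phi(f_r)$ are uniformly integrable. Hence the relative entropy $\lambda^0(\phi(f_r))$ of the two laws on $\mathcal G_r$ tends to zero.

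Under $\lambda^0$, the spins in the $p$ branches are independent given the tree. Among product measures, relative entropy is minimized by the product of the marginals. Therefore the mean of $I_r(c)$ under $\lambda^1$ is at most $\lambda^0(\phi(f_r))$. Since $I_r(c)$ is nonincreasing in $r$, it tends to zero almost surely at the typical clause, and hence at every clause by unimodularity. This is (\ref{D}).
\qed

These results have three limitations. Theorem \ref{main} approximates the local statistics of $\mu$ and does not show that $\mu$ itself is a factor. We have not estimated the radius of the local algorithm, which may be far larger than the depth of the circuit it matches. Finally, the proof of Theorem \ref{sens} does not extend to sensitivity $o(N)$, and we do not know whether the bound $\ALG(\alpha)$ holds in that generality.

\end{document}
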